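\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem*{introA}{Theorem \ref{spheres}}
\newtheorem*{introB}{Theorem \ref{main}}
\numberwithin{equation}{para}
\newcommand\ZZ{{\bf Z}}
\newcommand\CC{{\bf C}}
\newcommand\FF{{\bf F}}
\newcommand\HH{{\bf H}}
\newcommand\cT{{\mathcal T}}
\newcommand\cA{{\mathcal A}}
\newcommand\cP{{\mathcal P}}
\newcommand\tD{{\widetilde D}}
\newcommand\ta{{\widetilde a}}
\newcommand\bG{{\overline G}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Hyperbolic homology spheres with large injectivity radius}
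\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed hyperbolic integer homology $3$-spheres with arbitrarily large injectivity radius. This settles the integral form of a question of Cooper, which was left open by Brock and Dunfield. More generally, every finitely generated abelian group is the first homology group of closed, orientable hyperbolic $3$-manifolds with arbitrarily large injectivity radius.

The manifolds are Dehn fillings of finite covers of augmented link complements. The exact cancellation that is needed in homology comes from an application of Ramsey's theorem to the representations of a finite nilpotent group.
\end{abstract}

\maketitle

\section{Introduction}

The geometry of a closed, orientable hyperbolic $3$-manifold $M$ limits its homology from above. By the Margulis Lemma, the ratio
$$\dim H_1(M;\FF_p)/\vol M$$
is bounded independently of $M$ and of the prime $p$. Agol, Leininger and Margalit \cite{alm} gave the bound $334.08$. Guzman and Shalen lowered it to $168.602$ in \cite{gs1}, and to $157.763$ in \cite{gs2} when $\pi_1(M)$ contains no surface group of genus $2$, $3$ or $4$. The last hypothesis holds whenever the injectivity radius of $M$, which is half the length of its shortest closed geodesic, is large.

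This paper is about the other end of the range. Does a manifold that is geometrically large have to have any homology at all? Dehn surgery shows that large volume forces none. Cooper \cite[Problem 3.58]{kirby} asked whether there are hyperbolic rational homology spheres with arbitrarily large injectivity radius. Calegari and Dunfield \cite{cd} constructed a tower of such manifolds, assuming conjectures in number theory, and Boston and Ellenberg \cite{be} made the result unconditional.

Over $\ZZ$ the question has a different character, since manifolds with large injectivity radius are expected to have a great deal of torsion. Bergeron and Venkatesh \cite{bv} conjecture that in a congruence tower the torsion subgroup of $H_1$ has order roughly $\exp(\vol/6\pi)$; see also \cite{le}. Brock and Dunfield \cite{bd} constructed integer homology spheres in which the injectivity radius is large on all but a small fraction of the volume. Their examples contain very short geodesics, and they left open whether these can be avoided. Recently Guo \cite{guo} found cofinal towers of link complements in $S^3$. These have torsion-free homology, but they have cusps.

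We will prove:

\begin{introA}
For every $R>0$ there is a closed hyperbolic integer homology $3$-sphere whose injectivity radius is greater than $R$.
\end{introA}

In fact the injectivity radius places no restriction on the first homology group.

\begin{introB}
Let $\Lambda$ be a finitely generated abelian group, and let $R>0$. Then there is a closed, orientable hyperbolic $3$-manifold $M$ whose injectivity radius is greater than $R$, and such that $H_1(M;\ZZ)\cong\Lambda$.
\end{introB}

These manifolds are not constructed as covers of a fixed manifold, and the theorems say nothing about congruence towers.

As in \cite{bd}, the plan is to lengthen a Heegaard splitting by means of mapping classes that act trivially on homology. The difficulty is to find such classes which create no short geodesics. We now sketch how this is done.

The Heegaard surface $\Sigma$ is a branched cover of $S^2$ with group $G=P\times A$, where $P$ is a finite nilpotent group and $A$ is an abelian group of large exponent. We consider braids in which neighboring strands are twisted about each other many times. The geometry of such a braid is described by a circle packing, and its short geodesics involve only a few consecutive strands. If the images of consecutive strands in $G$ are independent, then none of these geodesics lifts to the cover.

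We also allow two strands to be merged into a cable, which is treated as a single strand and is later split again. This produces a thrice-punctured sphere that joins two distant parts of the braid. By a small change in the diagram we give it a wide collar, so that no short geodesic crosses it. Merging strands one at a time, we can therefore confine a braid to a small subsurface of $S^2$ without creating short geodesics in the cover.

For each irreducible representation $\sigma$ of $G$, we use this to construct a braid that acts trivially on the $\sigma$-isotypic part of $H_1(\Sigma)$. We first pass to a subsurface on which the abelian factor of $\sigma$ is trivial. Ramsey's theorem then gives a smaller subsurface on which the nilpotency class drops, and we proceed by induction. An iterated commutator of the resulting braids acts trivially on all of $H_1(\Sigma)$.

Once we have one such braid $\iota$, we can insert conjugates of it between any two operations without changing their effect on homology. This allows us to break a Dehn twist about a long curve of $\Sigma$ into many small shears, performed far apart from each other. A whole twist would create a short geodesic, but a small shear does not. The curves that can be treated in this way generate enough of the symplectic group to produce any prescribed homology group.

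Several ingredients are borrowed. The polyhedral model is that of Agol and D.~Thurston \cite{lackenby}, and our estimates for it are versions of the Length--Area Lemma of Rodin and Sullivan \cite{rs}. Intersecting the kernels of several representations by means of commutators is familiar from Long's work \cite{long}. Lemma \ref{basis} belongs to Janssen's theory of vanishing lattices \cite{janssen}. The hyperbolic metric is controlled by a theorem of Hamenst\"adt and J\"ackel \cite{hj}, which extends unpublished work of Tian.

Section \ref{s:pack} collects facts about circle packings. Section \ref{s:words} introduces the braids that we use, and Section \ref{s:short} describes their short geodesics. The group $G$ is chosen in Section \ref{s:cover}, and $\iota$ is constructed in Section \ref{s:trivial}. Dehn twists are treated in Section \ref{s:twists}. The main results are proved in Section \ref{s:main}.

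We will use the following conventions. A number $R\ge4$ is fixed until Theorem \ref{main}, and a closed geodesic, primitive or not, is called {\it short} if its length is at most $R$. The letter $C$ denotes a positive constant that depends at most on $R$, and may change from one occurrence to the next. We write $[x,y]=xyx^{-1}y^{-1}$. The lower central series of a group $F$ is $F=\gamma_1F\ge\gamma_2F\ge\cdots$, and $F^p$ is the subgroup generated by the $p$-th powers.

\section{Circle packings}\label{s:pack}

\begin{para}\label{polyhedron}
Let $\Theta\subset S^2$ be a trivalent graph that is dual to a simplicial triangulation. By the Koebe--Andreev--Thurston theorem \cite[Chapter 13]{thurston} there is a packing of round discs in $\partial\HH^3$, with one disc for each region of $\Theta$ and one tangency for each edge. The vertices of $\Theta$ correspond to the interstices.

The planes spanned by the boundaries of the discs, together with the planes through the three corners of each interstice, bound a right-angled ideal polyhedron $\cP$. We call the faces of the first kind {\it white}. The others are ideal triangles, and are called {\it black}. The double $E(\Theta)$ of $\cP$ along its white faces is the complement in $S^3$ of $\Theta$ and of open balls about its vertices. It has a totally geodesic thrice-punctured sphere in its boundary for each vertex, and an annular cusp for each edge; cf.\ the appendix to \cite{lackenby}.

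Let $X_0$ be an orientable manifold obtained by gluing the boundary components of $E(\Theta)$ in pairs by isometries. We choose the cusp neighborhoods of $X_0$ in which the meridians of the edges have length $1/2$. By Shimizu's lemma, their lifts to $\HH^3$ are horoballs at distance at least $\log4$ from each other. The complement of these neighborhoods is called the {\it thick part}. Each edge of $\Theta$ contributes to its boundary a flat annulus made of two rectangles.
\end{para}

\begin{lemma}\label{bounded}
The annulus belonging to an edge of a region with $s$ sides has width between $1/4$ and $s/4$. A geodesic segment of length at most $R$ that meets the thick part crosses faces with at most $s$ sides only a bounded number of times, the bound depending on $R$ and $s$.
\end{lemma}

\begin{proof}
Send the tangency corresponding to the edge to $\infty$, so that its two discs become half-planes at distance $1/4$. The two discs tangent to both have diameter $1/4$, and the width is the distance between their centers. They have disjoint interiors, and they are the ends of a chain of $s-1$ discs of diameter at most $1/4$. This proves the first assertion.

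It follows that the thick part of a face with at most $s$ sides has perimeter at most $Cs$. Lift the segment to $\HH^3$. Each such face that it crosses is then adjacent to a lifted rectangle at bounded distance from the segment. The parts of the horoballs lying behind distinct rectangles are disjoint, so a comparison of volumes bounds the number of these rectangles.
\end{proof}

A {\it chain} is a sequence of discs of the packing in which consecutive discs are tangent. Chains define a combinatorial distance between discs.

\begin{lemma}\label{length area}
Let $S_1,\ldots,S_r$ be disjoint sets of discs of the packing, not containing any of the discs named below, and set $\Xi=\sum_j1/\#S_j$.
\begin{enumerate}
\item If every chain from a disc $B$ to a disc $B'$ meets each $S_j$, then the planes spanned by $\partial B$ and $\partial B'$ are at distance at least $\Xi/C$.
\item Suppose that $B_1,B_2,B_3$ are mutually tangent unit discs in the plane, and that all the other discs lie in their bounded interstice. If every chain from a fourth disc $B$ to $B_3$ that avoids $B_1$ and $B_2$ meets each $S_j$, then $(\diam B)^2\le C/\Xi$.
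\end{enumerate}
\end{lemma}

\begin{proof}
The discs met by a generic line segment form a chain. For (1), make $\partial B$ and $\partial B'$ concentric about $0$, and give the annulus between them the metric $|dz|/|z|$. Its area is $2\pi$ times the distance in question. The angles subtended at $0$ by the discs of $S_j$ add up to at least $2\pi$, and a disc that subtends an angle $\theta$ has area at least $\theta^2/C$. By the Cauchy--Schwarz inequality, the discs of $S_j$ have total area at least $1/(C\,\#S_j)$. Now sum over $j$.

For (2), use the segments from $B$ to $B_3$ that are perpendicular to the line through the centers of $B_1$ and $B_2$. They show that the diameters of the discs of $S_j$ add up to at least $\diam B$, and we conclude in the same way, using Euclidean area.
\end{proof}

\begin{para}\label{log}
If $\#(S_1\cup\cdots\cup S_j)\le Cj^2$ for every $j$, then the Cauchy--Schwarz inequality, applied to dyadic intervals of indices, gives $\Xi\ge(\log r)/C$.
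\end{para}

\section{Admissible words}\label{s:words}

\begin{para}
A {\it configuration} is a finite collection of disjoint round discs in $S^2$ centered on the equator, numbered in cyclic order. The discs are called {\it strands}, and the arcs of the equator between them are called {\it gaps}. The {\it exterior} of the configuration is the complement of the interiors of the strands. We use three kinds of moves.
\begin{itemize}
\item A {\it crossing} with exponent $e$ in a given gap turns a disc containing the gap and its two strands rigidly through the angle $e\pi$, and is the identity outside a slightly larger disc. For $e=2$ it is a Dehn twist.
\item A {\it merge} replaces two adjacent strands by a single strand that contains both of them and the gap between them. The new strand is called a {\it cable}.
\item A {\it split} undoes a merge.
\end{itemize}
A {\it word} is a finite sequence of moves, read from left to right. It has an evident inverse. Merges, and crossings with exponent $\pm1$, are called {\it elementary moves}. A word is {\it pure} if the cables that it splits are exactly those that it has created, and the composition of its crossings is the identity on each initial strand. A pure word defines a mapping class of the exterior, relative to the boundary.
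\end{para}

The next definition involves positive integers $\ell\le m\le J$. We will choose $\ell$ and $m$ in terms of $R$, and $J$ will be very large. For a given configuration, let $\alpha$ be the product of the crossings with exponent $2J$ between the strands $1,2$, between the strands $3,4$, and so on. Let $\beta$ be the product, in order, of the crossings with exponent $2J$ in the remaining gaps.

\begin{definition}\label{admissible}
A word is {\it admissible} if it is divided into {\it steps}, each of which is a merge, a split, or a set of crossings in pairwise non-adjacent gaps, in such a way that the following conditions hold.
\begin{enumerate}
\item There are always more than $2m$ strands. Every exponent has the form $2aJ+b$, where $a\in\{\pm1,\pm2\}$ and $|b|\le3$.
\item Between any two crossings in one gap there is a crossing in an adjacent gap.
\item The gap that disappears in a merge is not crossed in the $\ell$ preceding steps, and the two gaps next to the new cable are not crossed in the $\ell$ following steps. The same holds for splits, with time reversed. If for each gap we leave out these steps, the gap is crossed at least once in any $10$ consecutive steps.
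\item Merges and splits are at least $J$ steps away from each other and from the ends of the word. No cable exists for more than $J^2$ steps.
\item The first and last steps have the form $\alpha^{\pm1}$.
\end{enumerate}
\end{definition}

\begin{para}\label{padding}
Let $v$ be a sequence of $s\ge1$ elementary moves in which there are always more than $2m$ strands, and let $J$ be large compared to $s$. By inserting crossings with even exponents we can make $v$ into an admissible word with at most $CsJ$ steps, which we call a {\it padding} of $v$. To do so, alternate $\alpha$ and $\beta$ at least $J$ times before and after each move, omit the crossings that are forbidden by (2) or (3), and absorb each crossing of $v$ into an inserted crossing in the same gap.
\end{para}

\begin{para}\label{bracket}
Given a positive integer $K$, we set
$$\zeta=(\beta\alpha)^K(\alpha\beta)^K,$$
where $\alpha\alpha$ is read as one step with exponents $4J$. If $g$ and $h$ are admissible and can be composed, then $g^{-1}$, $g\beta^{\pm1}h$ and $g\zeta^{\pm1}h$ are admissible, provided that no cable comes to last more than $J^2$ steps. If $g$ and $h$ are admissible pure words, then so is
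$$\{g,h\}:=(\beta\alpha)^{-K}\,g\,\zeta\,h\,\zeta^{-1}g^{-1}\zeta\,h^{-1}(\alpha\beta)^{-K}.$$
As a mapping class, $\{g,h\}$ is the conjugate of $[g,\zeta h\zeta^{-1}]$ by $(\beta\alpha)^K$.
\end{para}

\section{Short geodesics}\label{s:short}

\begin{para}\label{diagram}
Let $n>4m$ be even. The {\it base configuration} has $2n$ strands. Let $D\subset S^2$ be a round disc that contains the first $n$ of them and misses the others. The two gaps that meet $\partial D$ are called the {\it end gaps}. A {\it cap} is a ball bounded by $S^2$, with $n$ disjoint arcs in its equatorial disc, the $j$-th arc joining the centers of the strands $j$ and $2n+1-j$. Two strands joined by an arc are called {\it partners}.

We fix a word $u_0$, consisting of crossings outside the end gaps, that permutes the strands as follows. It leaves the strands of $D$ in their places. Outside $D$, it exchanges the $m$ strands nearest to each end gap with the next $m$. Thus, after $u_0$, no $m$ consecutive strands include two partners. We take $u_0$ to end with $\alpha$, to have a number of steps bounded in terms of $m$, and to satisfy \ref{admissible}(1)--(3) in all gaps other than the end gaps. For this purpose a gap in $D$ is regarded as continuing through the cap into the corresponding gap outside $D$.

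A {\it closed diagram} is a word $u_0wu_0^{-1}$, where $\alpha w\alpha^{-1}$ is an admissible pure word for the base configuration, with a cap at each end. It defines a link $L\subset S^3$, traced out by the centers of the original strands. For each crossing and each cable, remove from $S^3-L$ the horizontal circle that surrounds the two strands concerned. We call these circles the {\it twisting curves}, and we denote the resulting manifold by $X_0$.

Each twisting curve bounds, with the two strands inside it, a thrice-punctured sphere in $X_0$, which we call its {\it pants}. Regard a crossing as a merge followed at once by a split. Then the strands trace out a trivalent graph $\Theta$ in the sphere formed by the equators and the two equatorial discs, and $X_0$ cut along all the pants is $E(\Theta)$.

A region of $\Theta$ consists of a gap during an interval of time. Two regions in adjacent gaps share at most one edge. Two regions separated by a single gap share one edge for each crossing in that gap, and so at most one, by \ref{admissible}(2). The two regions on either side of a new cable have not met before, by \ref{admissible}(3); we take $\ell>20$. Hence $\Theta$ is dual to a simplicial triangulation, and $X_0$ is a hyperbolic manifold of the kind described in \ref{polyhedron}.
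\end{para}

\begin{lemma}\label{collar}
If $\ell$ is large enough in terms of $R$, no short geodesic of $X_0$ crosses the pants of a cable transversally.
\end{lemma}

\begin{proof}
Let $B_1,B_2,B_3$ be the discs around the vertex of $\Theta$ at which the cable is created, normalized as in Lemma \ref{length area}(2). By \ref{admissible}(3), the corresponding regions form a slit in the diagram that lasts about $2\ell$ steps. One region borders both sides of the earlier half of the slit, and each of the other two borders one side of the later half.

Measure distances between the other discs by chains that avoid $B_1,B_2,B_3$. Such a chain cannot cross the slit, and there are more than $2\ell$ strands. Hence for each disc $B$ there is an $i$ such that $B$ is at distance at least $\ell/C$ from every disc tangent to $B_i$. Let $S_j$ be the set of discs at distance $j$ from $B$, for $0<j<\ell/C$. If $B$ is within distance $\ell$ of the slit, then $\#(S_1\cup\cdots\cup S_j)\le Cj^2$, with $C$ independent of $\ell$. For the remaining discs $B$, we use instead the discs at distance $j$ from $B$ when $B$ is not within distance $\sqrt\ell$ of a region with more than $C$ sides. In both cases Lemma \ref{length area}(2) and \ref{log} give $(\diam B)^2\le C/\log\ell$.

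This leaves the discs near another slit or a cap, which are at least $J/C$ steps away. For these we take for $S_j$ the discs at distance $j$ from $B$, for $0<j<\sqrt J$. Their numbers grow at most quadratically, with a constant that depends on $\ell$ and $m$ but not on $J$, so the same bound holds when $J$ is large.

Thus all the discs other than the $B_i$ become small, and so do the circles through the corners of their interstices. When $\ell$ is large, the only faces of $\cP$ within distance $2R$ of the thick part of our black triangle are therefore the triangle and its three white neighbors. The same holds at the vertex where the cable is split. Suppose that a short geodesic crosses the pants, and lift one period of it, starting from a plane that covers the pants. The lift meets no other lift of a black face, so it must return to this plane. This is impossible.
\end{proof}

We fix such an $\ell$. Here and below, $J$ is taken to be large compared to all the constants that depend only on $R$.

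\begin{proposition}\label{words}
There are integers $m$, $m'$, $c$, $J_0$ and distinct primes $p_1,p_2$, depending only on $R$, with the following property. Let $J\equiv J_0\pmod{p_1p_2}$ be large. For any closed diagram, every short geodesic of $X_0$ is freely homotopic in $S^3-L$ to an element $W(y_1,\ldots,y_r)$ such that
\begin{enumerate}
\item the $y_j$ are loops around $r\le m$ consecutive strands at some moment of $w$, or meridians of $r\le m'$ distinct arcs of one cap; and
\item $W$ is an element of the free group $F$ of rank $r$ that is non-trivial in $F/(\gamma_{c+1}F)F^{p_i}$ for $i=1,2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Perturb the geodesic to be transverse to the faces. Its homotopy class is determined by the sequence of faces that it crosses, and by Lemma \ref{collar} we may assume that it avoids the pants of all cables. Passing through the pants of a crossing takes it from a vertex of $\Theta$ to an adjacent one.

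Away from $u_0^{\pm1}$, every region has at most $C$ sides, and a combinatorial ball of radius $j$ contains at most $Cj^2$ regions. These constants do not depend on $m$. By Lemma \ref{length area}(1) and \ref{log}, two faces that are crossed consecutively are at bounded combinatorial distance. By Lemma \ref{bounded}, the number of faces crossed is bounded. Hence a short geodesic that meets a face sufficiently far from $u_0^{\pm1}$ is represented by a loop of bounded complexity near a bounded part of the diagram.

This part contains at most one merge or split. Push the loop to a level just after it if it contains a split, and just before it otherwise. At each step the loop spreads by at most one strand on each side. This gives (1) for such geodesics, and determines $m\ge\ell$. Now the length of $u_0$ is bounded, so the same argument applies to the remaining geodesics with larger constants. We push these into the nearer cap, and this determines $m'$.

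Call the {\it type} of a short geodesic the following data: the part of the diagram used in this process, the pairs $(a,b)$ that describe its exponents, and the sequence of faces crossed. There are finitely many types, and each determines an element $W_J$ of a free group for every integer $J$. Fix one geodesic of a given type in one manifold $X_0$. Fill the twisting curves of the crossings in its part of the diagram, along the slopes that give the exponents $2aJ+b$, and let $J\to\infty$. By the hyperbolic Dehn surgery theorem \cite[Chapter 5]{thurston}, the geodesic stays non-trivial. Hence $W_J\ne1$ for large $J$.

Choose $J_0$ so that $W_{J_0}\ne1$ for every type. The Magnus expansion shows that these finitely many elements satisfy (2) for some $c$ and all large primes; choose two such primes. A Dehn twist conjugates some of the generators by a fixed element, so its $p_i$-th power acts trivially modulo $F^{p_i}$. Therefore $W_J\equiv W_{J_0}$ modulo $F^{p_i}$ whenever $J\equiv J_0\pmod{p_i}$.
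\end{proof}

\section{The choice of a cover}\label{s:cover}

We set $p=p_1p_2$.

\begin{lemma}\label{ramsey}
Given $j$ and $s$, there is an $s'\ge s$ with the following property. For every multilinear map $f:(\ZZ^{s'})^j\to\ZZ/p$ there are $s$ disjoint non-empty subsets of $\{1,\ldots,s'\}$ such that $f$ vanishes on the span of their characteristic vectors.
\end{lemma}

\begin{proof}
By Ramsey's theorem, if $s'$ is large there is a set of $s\cdot p\cdot j!$ indices on which $f(e_{i_1},\ldots,e_{i_j})$ depends only on the equalities and inequalities among $i_1,\ldots,i_j$. Divide it into $s$ consecutive parts of size $p\cdot j!$. Evaluate $f$ on $j$ characteristic vectors of parts, and expand. The number of terms with a given pattern of equalities and inequalities is zero or a non-empty product of numbers $\binom{p\cdot j!}{a}$ with $1\le a\le j$. Each of these is divisible by $p$.
\end{proof}

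\begin{para}\label{group}
Set $n_0=2m$. For $1\le j\le c$, let $n_j$ be the number $s'$ given by Lemma \ref{ramsey} for $s=n_{j-1}$. Set $d=\max(m',4m(n_c+1))$. These numbers depend only on $R$.

Now let $J\equiv J_0\pmod p$ be large. Choose distinct primes $q_1,q_2$ between $J^5$ and $2J^5$, and set
$$n=2n_c\lceil(\log J)^2\rceil,\qquad k=\lceil2d\log_2n\rceil.$$
With $F$ free of rank $k$, define
$$P_i=F/(\gamma_{c+1}F)F^{p_i},\qquad A_i=(\ZZ/q_i^5)^{d+2},\qquad G_i=P_i\times A_i,\qquad G=G_1\times G_2.$$
Let $\bG$ be the quotient of $G$ in which each $A_i$ is reduced modulo $q_i$. Since $\log\#P_i\le Ck^c$ and $k\le C\log\log J$, we have
\begin{equation}\label{size}
\#G\le J^C.
\end{equation}

Let $Y$ be the exterior of the base configuration, placed at the end of $u_0$, and let $x_1,\ldots,x_n$ be standard generators of $\pi_1(D\cap Y)$. Since $u_0$ preserves $D$, this group maps isomorphically onto the group of the complement of the arcs in the cap. Hence any $n$ elements $\rho(x_j)\in G$ define a homomorphism $\rho:\pi_1(Y)\to G$ that extends over the cap.

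For $T\subset\{1,\ldots,n\}$, let $x_T$ be the product of the $x_j$, $j\in T$, in increasing order. We divide $\{1,\ldots,n\}$ into $n_c$ equal intervals, called {\it blocks}.

The {\it label} of a strand is the image of its boundary curve in the abelianization $G^{\rm ab}$. Crossings do not change labels, the label of a cable is the sum of the labels inside it, and partners have opposite labels. Let $z_1,\ldots,z_n$ be the labels of the strands in $D$, and set $z_0=-\sum z_j$. Labels are said to be {\it $i$-independent} if they are linearly independent both in $G^{\rm ab}\otimes\FF_{p_i}$ and in $G^{\rm ab}\otimes\FF_{q_i}$.
\end{para}

\begin{definition}
A configuration is {\it good} if there is an $i\in\{1,2\}$ such that any $m$ consecutive strands have $i$-independent labels. A word is {\it good} if all the configurations through which it passes are good.
\end{definition}

A padding of a good word is good.

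\begin{lemma}\label{random}
If $J$ is large, $\rho$ can be chosen so that the following conditions hold.
\begin{enumerate}
\item For each block, every element of $G$ has the form $\rho(x_T)$ with $T$ a non-empty subset of that block.
\item Any $d$ of $z_0,\ldots,z_n$ are $i$-independent, for $i=1,2$.
\item There is a good word that starts from the base configuration, consists of merges, and collects the strands outside $D$ into one cable.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $\rho(x_j)$ independently and uniformly at random. For (1) we follow Erd\H{o}s and R\'enyi \cite{er}. The elements $\rho(x_T)$, $T\ne\emptyset$, are uniformly distributed and pairwise independent. By Chebyshev's inequality, a given block misses a given element with probability at most $\#G/(2^{n/n_c}-1)$. By (\ref{size}), (1) holds with probability tending to $1$.

Consider at most $d$ integer combinations of $z_1,\ldots,z_n$ whose coefficient vectors are independent modulo every prime. They fail to be $i$-independent with probability at most $p_i^{d-k}+q_i^{-2}\le Cn^{-2d}$. Hence (2) also holds with probability tending to $1$.

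For (3), start with a strand in the middle of those outside $D$, and add its neighbors to it, alternately on the two sides. By the choice of $u_0$, no $m$ consecutive strands ever include two unmerged partners. If they include the cable, they do not include the partner of the middle strand. Their coefficient vectors are therefore independent. There are at most $2n^2$ such sets to consider, and the same estimate applies.
\end{proof}

We fix such a $\rho$. The cable in (3) has label $z_0$. We number it $0$.

\begin{lemma}\label{reach}
Consider a partition of $\{0,\ldots,n\}$ into more than $2m$ parts, of which at most $n_c+1$ have more than one element. Suppose that, for some $i$, any $m$ parts have $i$-independent labels. Then there is a good word of at most $n^3$ elementary moves that leads from the base configuration to one whose strands are the parts.
\end{lemma}

\begin{proof}
We show that single elements can be detached from the parts, one at a time, so that any $m$ parts stay $i$-independent. Set $s=n_c+1$, and let $T$ be a part with more than $2s$ elements.

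Work modulo one of $p_i,q_i$. If detaching $j\in T$ destroys independence, then $z_j$ is a linear combination of the labels of the parts with more than one element, and of at most $m$ parts with one element. If this happened for $s+1$ elements $j$ of $T$, we could eliminate the former labels. This would give a non-trivial relation among at most $(s+1)(m+1)\le d$ of $z_0,\ldots,z_n$, contrary to Lemma \ref{random}(2). Hence at most $2s$ elements of $T$ are excluded by the two primes, and we can detach another. Once all parts have at most $2s$ elements, any further refinement has the required property, because $2sm\le d$.

Now perform the word in Lemma \ref{random}(3), and then reverse this process. Each merge is preceded by at most $n$ crossings that bring the two strands together. All the configurations are good, whatever the order of their strands.
\end{proof}

\section{A word that acts trivially on homology}\label{s:trivial}

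\begin{para}\label{trivial mod}
Let $Z$ be the exterior of a configuration, set $F=\pi_1(Z)$, and let $N$ be a normal subgroup of $F$. We denote by $\cT(N)$ the group of mapping classes $\phi$ of $Z$, relative to the boundary, with the following property: for every path $\gamma$ with endpoints in $\partial Z$, the closed path formed by $\phi(\gamma)$ and $\gamma$ belongs to $N$. We use three elementary facts.
\begin{enumerate}
\item We have $\cT(N\cap N')=\cT(N)\cap\cT(N')$. The group $\cT(N)$ is normalized by every mapping class that preserves $N$, and has finite index if $N$ does.
\item Since $Z$ is planar, its mapping classes act trivially on $H_1(Z)$. Hence the class of $\phi(\gamma)-\gamma$ is additive in $\phi$, and $\cT([F,F])$ contains every commutator.
\item Suppose that $\phi$ is supported in a subsurface $Z'$ and belongs to $\cT(N')$ there, for a normal subgroup $N'$ of $\pi_1(Z')$. If $N'$ maps into $N$, then $\phi\in\cT(N)$.
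\end{enumerate}
\end{para}

\begin{lemma}\label{combine}
Let $N'\le N$ be normal subgroups of finite index in $F$, and choose $K$ so that $(\alpha\beta)^K$ and $(\beta\alpha)^K$ belong to $\cT(N')$. For each irreducible complex representation $\sigma$ of $F/N$, let $N_\sigma\le F$ be its kernel, and suppose that we are given an admissible pure word
$$g_\sigma\in\cT(N')\cap\cT([N_\sigma,N_\sigma]).$$
Then the iterated bracket $\{g_{\sigma_1},\{g_{\sigma_2},\ldots\}\}$ of all the $g_\sigma$ belongs to $\cT(N')\cap\cT([N,N])$.
\end{lemma}

\begin{proof}
The group $\cT(N')$ preserves each $N_\sigma$, and so it normalizes each $\cT([N_\sigma,N_\sigma])$. By \ref{bracket}, the iterated bracket lies in all of these groups. It remains to see that $\bigcap_\sigma[N_\sigma,N_\sigma]\le[N,N]$. The Magnus embedding is a faithful affine action of $F/[N,N]$ on a sum of copies of $\CC[F/N]$. It is a product of affine actions with irreducible linear parts. In an action with linear part $\sigma$ the group $N_\sigma$ acts by translations, and so $[N_\sigma,N_\sigma]$ acts trivially.
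\end{proof}

Write $V_j(F)=(\gamma_{j+1}F)F^p$, so that $V_0(F)=F$.

\begin{proposition}\label{kappa}
For $0\le j\le c$, there is an admissible pure word $\kappa_j$ for a configuration of $n_j+1$ strands, having at most $CJ$ steps, such that
$$\kappa_j\in\cT(V_c(F))\cap\cT([V_j(F),V_j(F)]).$$
\end{proposition}

\begin{proof}
For each $j$, the group $\cT(V_c(F))$ is normal in the mapping class group. We take $K$ to be its index, which does not depend on $J$.

Set $\kappa_0=\{\alpha,\alpha\}$. It lies in $\cT([F,F])$ by \ref{trivial mod}(2), and in $\cT(V_c(F))$ because $\zeta$ does.

Let $j\ge1$, and let $\sigma$ be an irreducible representation of $F/V_j(F)$. The image of $\gamma_jF$ is central in this group. Hence $\sigma$ takes a $j$-fold commutator to a scalar $\exp(2\pi\sqrt{-1}f/p)$, where $f$ is a multilinear function of the homology classes of its entries. The first $n_j$ strands give a basis of $H_1(Z)$. Lemma \ref{ramsey} provides $n_{j-1}$ disjoint sets of strands such that $f$ vanishes on the span of their classes.

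Let $u$ be a padding of a sequence of at most $C$ elementary moves which collects each of these sets into one strand, and all the remaining strands into one more. Set
$$g_\sigma=u\,\beta\,\kappa_{j-1}\,\beta^{-1}u^{-1}.$$
This is an admissible pure word. As a mapping class it is a copy of $\kappa_{j-1}$ supported in a subsurface $Z'$, and $f$ vanishes on $H_1(Z')$. With $F'=\pi_1(Z')$, we therefore have $V_{j-1}(F')\le N_\sigma$. We also have $V_c(F')\le V_c(F)$. By \ref{trivial mod}(3), we may apply Lemma \ref{combine} with $N=V_j(F)$ and $N'=V_c(F)$, and this gives $\kappa_j$. The number of representations $\sigma$ does not depend on $J$, so $\kappa_j$ has at most $CJ$ steps.
\end{proof}

\begin{para}\label{bigK}
We return to the base configuration, and choose a base point of $Y$ on the boundary of a strand outside $D$. From now on we fix $K\ge J\cdot\#G$ so that $(\alpha\beta)^K$ and $(\beta\alpha)^K$ belong to $\cT(N')$, where $N'$ is the intersection of all subgroups of index at most $\#G$ in $\pi_1(Y)$. The symbol $\zeta$ will refer to this value of $K$.

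Let $\Sigma\to S^2$ be the regular branched cover defined by $\rho$.
\end{para}

\begin{proposition}\label{iota}
There is a good admissible pure word $\iota$ for the base configuration that lifts to a homeomorphism of $\Sigma$ fixing the points over the base point and acting trivially on $H_1(\Sigma;\ZZ)$.
\end{proposition}

\begin{proof}
An irreducible representation $\sigma$ of $G$ is the tensor product of a representation of $P_1\times P_2$ and a character $\chi$ of $A_1\times A_2$. The image of $\ker\chi$ in $A_1\otimes\FF_{q_1}$ has dimension at least $d+1>n_c$. By Lemma \ref{random}(1), we can therefore choose one subset of each block so that the $n_c$ labels of these subsets are $1$-independent and are killed by $\chi$.

These subsets and the complement of their union form a partition of $\{0,\ldots,n\}$. Apply Lemma \ref{reach} to it, let $u$ be a padding of the resulting word, and set $g_\sigma=u\beta\kappa_c\beta^{-1}u^{-1}$. This word has at most $Cn^3J<J^2$ steps, and is admissible. It is also good. Indeed, during $\kappa_c$ the strands are unions of the $n_c+1$ parts, and any proper subcollection of them has $1$-independent labels.

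The word $g_\sigma$ is a copy of $\kappa_c$ supported in a subsurface whose group $F'$ is killed by $\chi$. Since $\rho(V_c(F'))\le A_1\times A_2$, we have $V_c(F')\le N_\sigma$, and $[V_c(F'),V_c(F')]$ lies in $N:=\ker\rho$. Lemma \ref{combine}, applied with both of its subgroups equal to $N$, gives a good admissible pure word $\iota\in\cT([N,N])$. It acts trivially on $N/[N,N]$, which maps onto $H_1(\Sigma;\ZZ)$.
\end{proof}

\section{Dehn twists}\label{s:twists}

\begin{para}\label{slip}
A {\it state} is a connected, based cover of $Y$ of degree $\#G$ that factors through a regular cover with group $\bG$, in which the strands have the labels given by $\rho$. A state $s$ extends to a branched cover $\Sigma_s\to S^2$. The cover $\Sigma$ defines a state $s_0$.

We can carry a state along a word. Along the way we allow one more operation. Let $a$ be the boundary of a cable, and let $\ta$ be a component of its preimage whose degree over $a$ is at least $J^{25}$. Let $e$ be the order of the image of $a$ in $\bG$. A {\it slip} cuts the covering surface along $\ta$ and reglues it after a shift by $\pm e$ sheets. The new cover factors through the same regular cover with group $\bG$. We identify the new surface with the old one by a homeomorphism that is the identity outside a collar of $\ta$, and shears the collar by $e$ sheets. Since $e$ divides $\deg\ta$, a sequence of $(\deg\ta)/e$ equal slips restores the cover, and their composition is a Dehn twist about $\ta$.

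A {\it lifted word} consists of an initial state, a good admissible pure word for the base configuration, and at most one slip on each of its cables. It has a final state and an inverse, and induces a homeomorphism between the initial and final surfaces. A state is {\it accessible} if it is the final state of a lifted word that starts from $s_0$. An isomorphism $H_1(\Sigma_s)\to H_1(\Sigma_{s'})$ is {\it realizable} if $s$ is accessible and the isomorphism is induced by a lifted word.
\end{para}

\begin{lemma}\label{groupoid}
The realizable isomorphisms form a groupoid whose objects are the accessible states.
\end{lemma}

\begin{proof}
By \ref{bigK}, the word $\zeta$ carries every state to itself. Suppose that $w$ leads from $s_0$ to $s$. If $w'$ leads from $s$ to $s'$, then $w\zeta w'$ shows that $s'$ is accessible. By Proposition \ref{iota}, the word
$$\iota_s=w^{-1}\zeta\,\iota\,\zeta^{-1}w$$
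leads from $s$ to $s$ and acts trivially on homology. If $w_1$ ends at $s$ and $w_2$ begins at $s$, then $w_1\zeta\,\iota_s\,\zeta^{-1}w_2$ is a lifted word that induces the composition of their isomorphisms.
\end{proof}

\begin{para}\label{generic}
Represent $D$ as a disc in which the $n$ strands lie in order on a circle. For $T\subset\{1,\ldots,n\}$, let $a_T$ be the boundary of a neighborhood of the convex hull of the strands in $T$. It represents $x_T$.

Call an element of $G_i^{\rm ab}$ {\it generic} if it is not in the span of $m$ of the labels $z_0,\ldots,z_n$, either modulo $p_i$ or modulo $q_i$. Modulo each of these primes, the excluded elements are a proportion tending to $0$ of the whole vector space, and of any hyperplane in it, as $J\to\infty$.

Let $\cA$ be the family of sets $T$ with the following properties: $T$ meets at most four blocks; the label of $T$ is non-zero; and its component in each $G_i^{\rm ab}$ is zero or generic.

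Let $\tD\subset\Sigma$ be the preimage of $D$. It is connected by Lemma \ref{random}(1). The cover of the cap is a handlebody $\tD\times[0,1]$, so $H_1(\tD)$ is a direct summand of $H_1(\Sigma)$. Let $\Delta\subset H_1(\tD)$ be the set of classes of the components of the preimages of the curves $a_T$, $T\in\cA$. For $v\in H_1(\Sigma)$, we write $\tau_v(x)=x+\langle x,v\rangle v$, where $\langle\ ,\ \rangle$ is the intersection form.
\end{para}

\begin{proposition}\label{twist}
For every $v\in\Delta$, the transvection $\tau_v$ is realizable.
\end{proposition}

\begin{proof}
Let $\ta$ be a component of the preimage of $a_T$, where $T\in\cA$. Its degree is at least $q_i^5\ge J^{25}$ for some $i$. By \ref{slip} and Lemma \ref{groupoid}, it is enough to show that a single slip along such a component is realizable at every accessible state.

Apply Lemma \ref{reach} to the partition in which $T$ is the only part with more than one element, and call the resulting word $y$. Its crossings can be made inside $D$, and their signs are arbitrary. We let the strands belonging to $T$ always pass on the same side of the others, so that the boundary of the final cable corresponds to $a_T$. We must realize $y\theta y^{-1}$, where $\theta$ is a slip on this cable.

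Let $u$ be a padding of $y$. Both $u\beta u^{-1}$ and $u\theta\beta u^{-1}$ define lifted words, so $u\theta u^{-1}$ is realizable by Lemma \ref{groupoid}. It remains to realize the mapping class $yu^{-1}$ at every accessible state.

Let $t_1^{e_1},\ldots,t_r^{e_r}$ be the crossings inserted in passing from $y$ to $u$, where each $t_j$ has exponent $2$. Let $u_j$ be the part of $u$ that precedes $t_j^{e_j}$. Then
$$yu^{-1}=(u_1t_1u_1^{-1})^{-e_1}\cdots(u_rt_ru_r^{-1})^{-e_r}.$$
If $u'$ is obtained from $u$ by increasing $e_j$ by $1$, then $u'\beta u^{-1}$ is again a good admissible pure word. Hence $u_jt_ju_j^{-1}=(u'\beta u^{-1})(u\beta u^{-1})^{-1}$ is realizable at every accessible state.
\end{proof}

\begin{lemma}\label{span}
The set $\Delta$ generates $H_1(\tD;\ZZ)$.
\end{lemma}

\begin{proof}
Let $F=\langle x_1,\ldots,x_n\rangle$, and let $N$ be the kernel of $\rho|F$. We first show that $N$ is normally generated by the elements $x_T\in N$ for which $T$ meets at most three blocks.

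Let $F_1$ be the quotient of $F$ by these elements. If $T$ and $T'$ lie in different blocks and $\rho(x_T)=\rho(x_{T'})^{-1}$, then $x_T=x_{T'}^{-1}$ in $F_1$. By Lemma \ref{random}(1), it follows that for a set $T$ contained in a block, the image of $x_T$ in $F_1$ depends only on $\rho(x_T)$. This defines a map $G\to F_1$. The relators that meet three blocks show that it is a homomorphism. Its image contains the $x_j$, so $F_1=G$, as asserted.

Now $H_1(\tD)$ is a quotient of the $\ZZ[G]$-module $N^{\rm ab}$, and $\Delta$ is $G$-invariant. If the lemma is false, there is a non-zero module homomorphism $\xi$ from $N^{\rm ab}$ to a simple module $U$, such that $\xi(x_T^e)=0$ whenever $T\in\cA$ and $e$ is the order of $\rho(x_T)$. The module $U$ is a vector space over a finite prime field. Choose $i$ so that its characteristic does not divide $\#G_i$.

There is an element $g\in G_i$, with generic image in $G_i^{\rm ab}$, that fixes a non-zero vector of $U$. To see this, extend scalars to an algebraically closed field, and take an irreducible $G_i$-submodule $\sigma\otimes\chi$. Choose the $A_i$-component of $g$ in $\ker\chi$. If $\sigma$ has dimension $1$, choose the $P_i$-component in $\ker\sigma$. Otherwise $\sigma$ is induced from a normal subgroup of index $p_i$. An element outside this subgroup has order $p_i$ and permutes the $p_i$ summands cyclically, so it has a non-zero fixed vector. By \ref{generic}, these choices can be made generically.

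Let $e$ be the order of $g$, and set $\nu_g=1+g+\cdots+g^{e-1}$. Since $e$ is invertible in the field, we have $\nu_gU\ne0$.

Let $x_T$ be one of the relators above, let $g'$ be any conjugate of $g$, and choose $T'$ in a block disjoint from $T$ so that $\rho(x_{T'})=g'$. Then $T'$ and $T\cup T'$ belong to $\cA$. The element $x_{T\cup T'}$ is conjugate to $x_{T'}r$, where $r$ is a conjugate of $x_T$ that depends only on the choice of the block. In $N^{\rm ab}$ we have
$$(x_{T'}r)^e=x_{T'}^e+\nu_{g'}r.$$
Hence $\nu_{g'}\xi(r)=0$ for every $g'$, which means that $\nu_g$ kills the submodule generated by $\xi(r)$. Since $U$ is simple, $\xi(r)=0$. Thus $\xi$ kills all the relators, a contradiction.
\end{proof}

\begin{lemma}\label{connected}
Join two elements of $\Delta$ by an edge if their intersection number is $\pm1$. The resulting graph is connected, and has at least one edge.
\end{lemma}

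\begin{proof}
Regard the blocks as cyclically ordered. There are more than $20$ of them. Let $T\in\cA$, let $I,I'$ be consecutive blocks disjoint from $T$, and let $T'\in\cA$ be a subset of $I'$. Let $j$ be the last element of $T$ before $I$, and let $j'$ be the first element of $T'$.

By Lemma \ref{random}(1), a set $S=\{j,j'\}\cup S'$ with $S'\subset I$ can be given any label. We require both components of this label to be generic. We also require that, modulo each of the four primes, it lie outside the span of $z_j$, $z_{j'}$ and the labels of $T$ and $T'$. More than half of the elements of $G^{\rm ab}$ satisfy these requirements, and they imply that $S\in\cA$.

The curves $a_S$ and $a_T$ meet in two points, and the discs that they bound have only the strand $j$ in common. Consider components of their preimages that pass through a common point over the first of the two. Another common point over the first would give a non-trivial power of $\rho(a_S)$ that is a power of $\rho(a_T)$. This is excluded by the choice of the label of $S$, whose order is the exponent of $G$. A common point over the second would put $z_j$ in the span of the labels of $S$ and $T$. This is also excluded, since a component of the label of $T$ is generic. Hence the two components meet exactly once. The same holds for $a_S$ and $a_{T'}$.

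The group $G$ acts on the graph. Consider a component of the graph that contains a class lying over $a_T$. For each choice of $S$ it contains a class lying over $a_S$, so its stabilizer contains a conjugate of $\rho(x_S)$. Hence the stabilizer maps onto $G^{\rm ab}$. As $G$ is nilpotent, the stabilizer is $G$.

Thus all the classes lying over $a_T$ and $a_{T'}$ belong to one component. In this way every member of $\cA$ is joined to one that is contained in a block. Any two of the latter that lie in distinct, non-adjacent blocks are joined to each other, and the lemma follows.
\end{proof}

\begin{lemma}\label{basis}
There is a basis $v_1,\ldots,v_r$ of $H_1(\tD;\ZZ)$ such that each $\tau_{v_j}$ is realizable.
\end{lemma}

\begin{proof}
Let $\Delta'$ be the set of all $v\in H_1(\tD)$ for which $\tau_v$ is realizable. It contains $\Delta$, and is invariant under $-1$ and under the transvections in its elements. Choose $e,f\in\Delta$ with $\langle e,f\rangle=1$. Let $H_0$ be their orthogonal complement in $H_1(\tD)$, and set
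$$S=\{v\in H_0:e+v\in\Delta'\}.$$

The transvections $\tau_e,\tau_f$ generate ${\rm SL}_2(\ZZ)$ and fix $H_0$. Hence for $v\in S$ we have $-v\in S$ and $f\pm v\in\Delta'$. For $v,v'\in S$,
$$\tau_{f+v}\tau_{f-v}^{-1}(e+v')=e+v'+2v+2\langle v',v\rangle f.$$
Applying a power of $\tau_f$, we find that $v'+2v\in S$.

Next let $\Gamma$ be the group generated by $-1$, by $\tau_f$, and by the $\tau_{e+v}$ with $v\in S$. Suppose that $\delta\in\Delta'$ has intersection number $\pm1$ with an element of $\Gamma f$. After applying an element of $\Gamma$ we may assume that $\langle\delta,f\rangle=1$, and then that $\delta=e+v$ with $v\in H_0$. Now $v\in S$, and $\tau_\delta\tau_f\delta=f$. Thus $\delta\in\Gamma f$. By Lemma \ref{connected} we have $\Delta\subset\Gamma f$. Since $\Gamma f$ lies in the span of $e$, $f$ and $S$, Lemma \ref{span} shows that $S$ generates $H_0$.

It follows that $S$ is a union of cosets of $2H_0$ which span $H_0/2H_0$. Every basis of $H_0/2H_0$ lifts to a basis of $H_0$, so $S$ contains a basis of $H_0$. As $v$ ranges over it, the vectors $e$, $f$ and $e+v$ form the required basis.
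\end{proof}

\section{Proofs of the main results}\label{s:main}

We will use the following special case of \cite[Theorem 1]{hj}.

\begin{theorem}[Hamenst\"adt--J\"ackel]\label{stability}
For every $\delta\in(0,2)$ and $\eta>0$ there is an $\varepsilon>0$ with the following property. Let $(M,g)$ be a closed Riemannian $3$-manifold with sectional curvatures in $[-1-\varepsilon,-1+\varepsilon]$, injectivity radius at least $1$, and $|\nabla\Ric|\le1$. Suppose that
$$\int_Me^{-(2-\delta)\dist(x,y)}\,|\Ric+2g|^2(y)\,d\vol(y)\le\varepsilon^2$$
for every $x\in M$. Then $M$ has a hyperbolic metric that is $\eta$-close to $g$ in the $C^2$ norm.
\end{theorem}

Let $w$ be a lifted word from $s_0$ to $s_0$. Then $\zeta w\zeta^{-1}$ induces a homeomorphism of $\Sigma$. We denote by $M(w)$ the closed, orientable manifold obtained by using it to glue together two copies of the handlebody $\tD\times[0,1]$.

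\begin{proposition}\label{geometry}
If $J$ is large enough in terms of $R$, then for every such $w$ the manifold $M(w)$ has a hyperbolic metric in which every closed geodesic is longer than $R/4$.
\end{proposition}

\begin{proof}
Let $X_0$ be the manifold defined by the closed diagram $u_0\zeta w\zeta^{-1}u_0^{-1}$. The covers before and after a slip agree away from the boundary of the cable, and this curve has been removed from $X_0$. Hence the covers of the level surfaces and of the caps fit together to form a cover $X\to X_0$ of degree $\#G$, and $M=M(w)$ is a Dehn filling of $X$. This cover factors through the regular cover defined by a homomorphism $\pi_1(S^3-L)\to\bG$.

{\it Step 1: $X$ has no short geodesics.} Elements of $P_i$ that are independent in $P_i^{\rm ab}$ are part of a free basis of the relatively free group $P_i$. Let $W(y_1,\ldots,y_r)$ represent a short geodesic of $X_0$, as in Proposition \ref{words}. The labels of the $y_j$ are $i$-independent for some $i$, either because the word is good or by Lemma \ref{random}(2). Hence $W(y_1,\ldots,y_r)$ has non-trivial image in $P_i$, and the geodesic does not lift to $X$.

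{\it Step 2: the filling slopes.} Lift the cusp neighborhoods of \ref{polyhedron} to $X$. For a given cusp, let $\mu$ be the length of the filling slope and let $\omega$ be the area of the boundary torus. We claim that
\begin{equation}\label{slopes}
J/C\le\mu\le J^C\quad\text{and}\quad\omega/\mu^2\ge J/C.
\end{equation}
The cusp lies over a twisting curve or over a component of $L$. Let $b$ be the degree with which the corresponding horizontal circle is covered. Its label is non-zero modulo $q_1$ or $q_2$, so $b\ge J^5$. We use the widths given by Lemma \ref{bounded}.

Over a twisting curve we have $\omega\ge b/C$. For a crossing, the slope traverses one annulus and winds around it between $J-2$ and $2J+2$ times. For a cable, it traverses between $J/C$ and $CJ^2$ annuli by \ref{admissible}(3) and (4), with bounded winding in each. Thus $J/C\le\mu\le CJ^2$ if there is no slip. A slip adds at most $pq_1q_2\le CJ^{10}$ turns, and in this case $b\ge J^{25}$.

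Over a component of $L$ the slope is the lifted horizontal circle, so $\mu=b/2$. Every strand is crossed at least $K$ times during $\zeta$, so $\omega\ge bK/C$. Since $K\ge J\cdot\#G\ge Jb$, the claim follows in all cases.

{\it Step 3: an approximate metric.} Write the metric on each cusp neighborhood as $dr^2+\frac14e^{2r}(d\theta^2+dz^2)$, for $r\le r_0=\log(\mu/\pi)$, where the circle $0\le\theta\le2\pi$ is the slope. Replace it by the tube metric $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2$, interpolating over $r_0-1\le r\le r_0$. This gives a metric $g$ on $M$ that is hyperbolic outside the interpolating collars. In the collars, the sectional curvatures are within $CJ^{-2}$ of $-1$, and $|\nabla\Ric|\le CJ^{-2}$. The core of a tube has length $2\pi\omega/\mu^2\ge J/C$.

Suppose that $g$ has a closed geodesic of length at most $R/2$. Since $g$ is negatively curved and the cores are long, it is not homotopic into a tube. It therefore stays within distance $R$ of the complement of the tubes. For large $J$, the metric $g$ is close to the metric of $X$ in this region. We obtain a non-trivial, non-peripheral closed curve of length at most $R$ in $X$, contrary to Step 1. In particular, $g$ has injectivity radius at least $1$.

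{\it Step 4: the integral.} Let $\Omega$ be the union of the collars. We claim that, for every metric ball $B$ of radius $r$ in $M$,
\begin{equation}\label{growth}
\vol(\Omega\cap B)\le J^{C_1}(r+1),
\end{equation}
where $C_1\ge1$ depends only on $R$. Each point of $\Omega$ lies over an edge of $\Theta$, and so has a time, measured in steps and defined up to a bounded error. The points with a given time have volume at most $Cn\cdot\#G$. By (\ref{size}), it is enough to show that the times of the endpoints of a geodesic segment of length $r$ differ by at most $J^C(r+1)$.

By \ref{polyhedron} and Lemma \ref{bounded}, the tubes and the faces cut the segment into at most $C(r+1)$ pieces. Passing through the pants of a twisting curve, or through a tube over a twisting curve, changes the time by at most $CJ^2$. In a tube over $L$, the time is a function of the coordinate $z$, and changes at a rate of at most $C\mu\le J^C$. Finally, the regions of $\Theta$ present at one moment form a set of at most $2n$ discs that separates the earlier regions from the later ones. By Lemma \ref{length area}(1), a piece of length $t$ in a copy of $\cP$ changes the time by at most $Cn(t+1)$. This proves (\ref{growth}).

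Set $\delta=1/C_1$. For large $J$, volume comparison gives $\vol B\le Ce^{(2+\delta)r}$. We use this bound for $r\le2C_1\log J$, and (\ref{growth}) for larger $r$. More precisely, since the curvature tends to $-1$, we may use the exponent $2+\delta/2$ in the first range. The integral in Theorem \ref{stability} is then at most
$$CJ^{-4}\bigl(e^{(3\delta/2)\cdot2C_1\log J}+1\bigr)\le CJ^{-1}.$$
For large $J$, Theorem \ref{stability} gives a hyperbolic metric that is $2$-bilipschitz to $g$. The proposition now follows from Step 3.
\end{proof}

\begin{theorem}\label{main}
Let $\Lambda$ be a finitely generated abelian group, and let $R>0$. Then there is a closed, orientable hyperbolic $3$-manifold $M$ whose injectivity radius is greater than $R$, and such that $H_1(M;\ZZ)\cong\Lambda$.
\end{theorem}

\begin{proof}
Carry out the constructions above with $8R+4$ in place of $R$. Let $v_1,\ldots,v_r$ be the basis given by Lemma \ref{basis}. By the Riemann--Hurwitz formula, $r\to\infty$ as $J\to\infty$. We may therefore write $\Lambda=\bigoplus_{j=1}^r\ZZ/e_j$, with integers $e_j\ge0$. Set
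$$h_j=\tau_{v_j}^{e_j}\circ\cdots\circ\tau_{v_1}^{e_1},\qquad h=h_r.$$
By Lemma \ref{groupoid}, $h$ is induced by a lifted word $w'$ from $s_0$ to $s_0$. Put $w=\iota\,\zeta^{-1}w'\zeta\,\iota$. Then $\zeta w\zeta^{-1}$ also induces $h$. By Proposition \ref{geometry}, the manifold $M=M(w)$ is hyperbolic, with injectivity radius greater than $R$.

Let $Q\le H_1(\Sigma)$ be the kernel of the map to the homology of the handlebody. Then $H_1(\Sigma)=Q\oplus H_1(\tD)$, and the intersection form identifies $Q$ with the dual of $H_1(\tD)$. Hence $H_1(M)=H_1(\Sigma)/(Q+hQ)$ is the cokernel of $h-1:Q\to H_1(\tD)$. Let $v_1^*,\ldots,v_r^*$ be the basis of $Q$ dual to $v_1,\ldots,v_r$. We have
$$(h-1)v_s^*=\sum_{j=1}^re_j\,\langle h_{j-1}v_s^*,v_j\rangle\,v_j.$$
For $j\le s$ we have $h_{j-1}v_s^*=v_s^*$. Thus the matrix $(\langle h_{j-1}v_s^*,v_j\rangle)$ is triangular with diagonal entries $1$, and the cokernel is $\bigoplus\ZZ/e_j=\Lambda$.
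\end{proof}

\begin{theorem}\label{spheres}
For every $R>0$ there is a closed hyperbolic integer homology $3$-sphere whose injectivity radius is greater than $R$.
\end{theorem}

\begin{proof}
Take $\Lambda=0$ in Theorem \ref{main}, and apply Poincar\'e duality.
\end{proof}

\end{document}
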